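\documentclass{amsart}

\usepackage{amssymb,amsfonts}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}\nolimits}
\newcommand{\indK}{\ind^{K}}
\newcommand{\indu}{\ind^{u}}
\newcommand{\indh}{\ind^{h}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Autf}{\operatorname{Autf}}

\title{Kim-independence without the existence axiom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
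We develop Kim-independence over arbitrary sets, and over hyperimaginaries, in every NSOP$_1$ theory. Earlier treatments either work over models or assume the existence axiom for forking, which can fail. Our generic sequences come instead from the bounds of the Lascar--Poizat fundamental order, which always exist. We prove Kim's lemma, local character, symmetry, the independence theorem for Lascar strong types, transitivity and witnessing, and show that each of them is equivalent to NSOP$_1$. It follows that every NSOP$_1$ theory is $G$-compact.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In a simple theory, non-forking is well behaved over every set of parameters. In particular, the independence theorem holds for Lascar strong types, and as a result equality of Lascar strong types is type-definable \cite{KP97}. Kaplan and Ramsey found the counterpart of non-forking for the larger class of NSOP$_1$ theories. Their main theorem \cite[Theorem 8.1]{KR20} says that NSOP$_1$ is equivalent to each of Kim's lemma, local character, symmetry and the independence theorem for \emph{Kim-independence}. Local character was sharpened in \cite{KRS19}, and transitivity and witnessing were added to the list in \cite{KR21}. In all of these results the base is a model. The reason is that Kim-dividing means dividing along a generic sequence, the generic sequences of \cite{KR20} come from invariant types, and a type over a set may have no invariant extension.

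Dobrowolski, Kim and Ramsey \cite{DKR22} replaced invariant Morley sequences by non-forking ones. Assuming the \emph{existence axiom}, which says that no type forks over its own domain, they proved Kim's lemma, symmetry and the independence theorem for Lascar strong types over all sets, and deduced $G$-compactness. Under the same assumption, Chernikov, Kim and Ramsey \cite{CKR23} obtained further properties, including transitivity and witnessing. Bossut \cite{Bos22} extended this work to hyperimaginaries, assuming existence over them. It was hoped that the assumption would prove automatic, but Mutchnik \cite{Mut24} constructed an NSOP$_1$ theory in which it fails. Without it, Kim, Kim and Lee \cite{KKL24} showed that no type Kim-forks over its domain in the sense of \cite{DKR22}. However, the definition itself then degenerates: if $\tp(b/A)$ forks over $A$, it has no Morley sequence, and not even $x=b$ Kim-divides. To our knowledge, it has remained open whether a general NSOP$_1$ theory has a theory of independence over sets, and whether it is $G$-compact (compare \cite{Rze18}).

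We answer both questions positively. We define Kim-dividing over an arbitrary set and prove that \emph{in every NSOP$_1$ theory, Kim's lemma, local character, symmetry, the independence theorem for Lascar strong types, transitivity and witnessing hold over all sets, and each of these properties characterizes NSOP$_1$} (Theorem \ref{main}). With the exception of local character, which we state for real sets, the results allow the base to consist of hyperimaginaries. In an NSOP$_1$ theory our relation agrees with that of \cite{KR20} over models, and with that of \cite{DKR22} when existence holds. We deduce that every NSOP$_1$ theory is $G$-compact over every base, and that $G^{00}_A=G^{000}_A$ for its definable groups. By \cite{Mut25} and the recent preprint \cite{Che26}, the classes NSOP$_1$ and NSOP$_3$ coincide, so the results apply to all NSOP$_3$ theories. We do not use this equality.

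Our generic sequences come from the approach of Lascar and Poizat to forking in stable theories \cite{LP79}. Among the extensions of a type to models, consider those that represent a minimal set of formulas. They exist in any theory, by Zorn's lemma, and they are closely related to the maximal pattern types of Hrushovski \cite{Hru19}. They may fork. Nevertheless, we show that in an NSOP$_1$ theory they all agree on which formulas Kim-divide. The main tool is a descent lemma (Lemma \ref{descent}), valid in any theory. It says that such an extension, though it need not be an heir over a given model $N$, is an heir over another model whose type is finitely satisfiable in $N$. The new model inherits all equalities of types over $N$, and this lets us move configurations to a model and apply the known theory there. The idea of reducing to models through the fundamental order appears in \cite{DKR22}, where the set of represented formulas is maximized and existence is used to produce the models.

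Section \ref{prelim} collects the results we quote. Section \ref{bounds} studies bounds in an arbitrary theory. We prove Kim's lemma in Section \ref{kimdiv}, symmetry in Section \ref{symm}, and the independence theorem and $G$-compactness in Section \ref{it}. Section \ref{witn} treats witnessing, transitivity and local character. In Section \ref{char} we assemble the main theorem and show that our relation is the only one with these properties.

\section{Preliminaries}\label{prelim}

\subsection{Bases}

We work in a monster model $\M$ of a complete $L$-theory $T$. Tuples $a,b,c,\ldots$ and sets $C,D,\ldots$ are small and consist of real elements; tuples may be infinite. Models are small elementary submodels of $\M$.

A \emph{base} $A$ is a small set of hyperimaginaries, for instance a set of real elements. An \emph{$A$-model} is a model containing a representative of each element of $A$. An \emph{$A$-relation} is a type-definable set of tuples which is invariant under $\Aut(\M/A)$. We write $a\equiv_A b$ if $a$ and $b$ are conjugate under this group. A reader interested only in real $A$ may read ``model containing $A$'' for ``$A$-model'' and ``partial type over $A$'' for ``$A$-relation''.

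We use the following standard facts freely. An $A$-relation is defined by a partial type over any $A$-model. The relation $x\equiv_A y$ and each of its classes, which we call \emph{orbits}, are $A$-relations. The $A$-relations are closed under small conjunctions and existential quantification. Consequently, if we use Ramsey's theorem and compactness to extract a sequence indiscernible over an $A$-model, then every $A$-relation that held of all increasing tuples continues to hold.

An $A$-relation $R(x;y)$ is \emph{consistent along} $I=(b_i)_{i<\omega}$ if some $a$ satisfies $R(a;b_i)$ for all $i$. If $I$ is $A$-indiscernible and starts with $b$, then, by extraction, the orbit of $(a,b)$ is consistent along $I$ if and only if some $I'\equiv_{Ab}I$ is $Aa$-indiscernible. We write $I^{-}$ for $(b_i)_{i>0}$.

The group $\Autf(\M/A)$ is generated by the pointwise stabilizers of the $A$-models. Its orbits are the \emph{Lascar strong types} over $A$, and we write $a\equiv^L_A b$ for equality of these. There are boundedly many in each tuple of variables, and $\Aut(\M/A)$ permutes them. The terms of an $A$-indiscernible sequence have the same Lascar strong type over $A$.

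\subsection{Coheirs}

For a model $N$, we write $C\indu_N D$ if $\tp(C/ND)$ is finitely satisfiable in $N$. A \emph{coheir sequence} over $N$ is a Morley sequence $(b_i)_{i<\omega}$ over $N$ in a global type finitely satisfiable in $N$. It satisfies $b_{>i}\indu_N b_{\leq i}$.

\begin{lem}\label{coheir}
Let $N$ be a model.
\begin{enumerate}
\item If $C\indu_N D$ and $E$ is any set, there is $C'\equiv_{ND}C$ with $C'\indu_N DE$, and there is $E'\equiv_{NC}E$ with $CE'\indu_N D$.
\item If $C\indu_N D$ and $d\equiv_N d'$ are tuples from $D$, then $d\equiv_{NC}d'$. Hence if $a$ and $I$ lie in $D$ and $I$ is $Na$-indiscernible, then $I$ is $NCa$-indiscernible.
\item If $N'$ is a model, $N'\indu_N D$ and $C\indu_{N'}ND$, then $C\indu_N D$.
\item If $\lambda\geq|T|+|b|$ and $(M_i)_{i<\lambda^+}$ is an increasing continuous chain of models of size at most $\lambda$, then $M_{\delta+1}\indu_{M_\delta}b$ for some $\delta<\lambda^+$.
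\end{enumerate}
\end{lem}

\begin{proof}
Parts (1)--(3) are standard. For (4), choose for each $i$ some $f(i)<\lambda^+$ such that every formula over $M_ib$ with a solution in the union of the chain has a solution in $M_{f(i)}$. Any limit ordinal $\delta<\lambda^+$ closed under $f$ will do.
\end{proof}

\subsection{Kim-independence over models}

The following criterion may serve as the definition of SOP$_1$. We write $\overline c_i$ for $(c_{i,0},c_{i,1})$.

\begin{fact}[{\cite[Proposition 2.4, Remark 2.5]{KR20}}]\label{array}
$T$ has SOP$_1$ if and only if there are $\varphi(x;y)$, $k<\omega$ and $(\overline c_i)_{i<\omega}$ such that $c_{i,0}\equiv_{\overline c_{<i}}c_{i,1}$ for all $i$, the set $\{\varphi(x;c_{i,0}):i<\omega\}$ is consistent, and $\{\varphi(x;c_{i,1}):i<\omega\}$ is $k$-inconsistent. In that case one may take $k=2$ and have the equalities of types hold in a Skolemization of $T$.
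\end{fact}

Following \cite{KR20}, a partial type $\Sigma(x;b)$ over $Mb$ \emph{Kim-divides over the model} $M$ if $\Sigma(x;y)$ is inconsistent along a Morley sequence over $M$ in some global $M$-invariant extension of $\tp(b/M)$. For NSOP$_1$ theories, $a\indK_M b$ means that $\tp(a/Mb)$ does not Kim-divide over $M$. It is implied by $a\indu_M b$.

\begin{fact}\label{models}
Suppose $T$ is NSOP$_1$ and $M$ is a model.
\begin{enumerate}
\item If a partial type over $Mb$ does not Kim-divide over $M$, then for every $c$ it has a realization $a$ with $a\indK_M bc$ \cite[Propositions 3.19 and 3.20]{KR20}.
\item $a\indK_M b$ if and only if $b\indK_M a$ \cite[Theorem 5.16]{KR20}.
\item If $a_0\equiv_M a_1$, $a_0\indK_M b$, $a_1\indK_M c$ and $b\indK_M c$, then there is $a$ with $a\equiv_{Mb}a_0$, $a\equiv_{Mc}a_1$, $a\indK_M bc$, $b\indK_M ac$ and $c\indK_M ab$ \cite[Theorem 6.5]{KR20}, \cite[Theorem 2.13]{KrR18}.
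\item If $I=(b_i)_{i<\omega}$ is $M$-indiscernible and $b_i\indK_M b_{<i}$ for all $i$, then a partial type $\Sigma(x;b_0)$ over $Mb_0$ Kim-divides over $M$ if and only if $\Sigma$ is inconsistent along $I$ \cite[Lemma 7.6]{KR20}, \cite[main theorem]{KR21}.
\end{enumerate}
\end{fact}

We call $I=(b_i)_{i<\omega}$ a \emph{test sequence over} $M$ if it is $M$-indiscernible and $I^-\indu_M b_0$. Coheir sequences are examples. The conclusion of Fact \ref{models}(4) holds for test sequences. Indeed, symmetry gives $b_i\indK_M b_{>i}$, and reversing the order of an indiscernible sequence does not affect consistency along it.

\section{Bounds}\label{bounds}

In this section $T$ is arbitrary and $A$ is a base.

\subsection{Schemes and bounds}

\begin{defn}
Fix a tuple of variables $x$. Let $\Phi$ be a set of $A$-relations $S(x;y)$, where $y$ is a finite, possibly empty, tuple of variables depending on $S$.
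\begin{enumerate}
\item We write $b\models\Phi|C$ if $S(b;c)$ holds for all $S\in\Phi$ and all tuples $c$ from $C$.
\item $\Phi$ is a \emph{scheme} over $A$ if $\Phi|C$ has a realization for every $C$. A \emph{bound} over $A$ is a scheme over $A$ which is maximal under inclusion.
\item We write $b\indh_A C$ if $b\models\Phi|C$ for some bound $\Phi$ over $A$.
\item For an $A$-model $N$, we let $\Phi_A(b/N)$ be the set of all $A$-relations $S(x;y)$ such that $S(b;n)$ holds for every $n$ from $N$.
\end{enumerate}
\end{defn}

By compactness and Zorn's lemma, every scheme is contained in a bound. For real $A$, the set $\Phi_A(b/N)$ records which $L(A)$-formulas are not represented in $\tp(b/N)$, so our bounds correspond to those of \cite{LP79}. Note that $\Phi_A(b/N)$ contains the orbit of $b$. Note also that, for fixed $\Phi$, the condition $x\models\Phi|z$ is an $A$-relation in $(x,z)$.

\begin{lem}\label{scheme}
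Let $N$ be an $A$-model.
\begin{enumerate}
\item If $b\models\Phi|NC$ and $D\indu_N bC$, then $b\models\Phi|NCD$.
\item $\Phi_A(b/N)$ is a scheme.
\item If $b'\models\Phi_A(b/N)|C$, then for any $D$ there is $C'$ with $bC'\equiv_A b'C$ and $C'\indu_N bD$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Each $S\in\Phi$ is a partial type over $N$. If $S(b;c,d)$ failed with $c$ from $NC$ and $d$ from $D$, then by finite satisfiability $S(b;c,n)$ would fail for some $n$ from $N$.

(2) Given $C$, choose $b'\equiv_N b$ with $C\indu_N b'$ and apply (1).

(3) Let $c$ enumerate $C$. Let $\Sigma(x,z)$ be a partial type over $N$, closed under conjunction, which defines the orbit of $(b',c)$. We claim that $\Sigma(b,z)$ is finitely satisfiable in $N$. Otherwise, there is $\psi(x,z_0)\in\Sigma$, with $z_0$ a finite subtuple of $z$, such that $\psi(b,z_0)$ has no solution in $N$. Let $S(x;z_0)$ say that some $A$-conjugate of $(x,z_0)$ satisfies $\neg\psi$. This is an $A$-relation, and it belongs to $\Phi_A(b/N)$. So $S(b';c_0)$ holds for the corresponding subtuple $c_0$ of $c$. This is impossible, as every $A$-conjugate of $(b',c)$ satisfies $\Sigma$.

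Now extend $\Sigma(b,z)$ to a complete type over $NbD$ finitely satisfiable in $N$, and let $C'$ realize it.
\end{proof}

Suppose $\Phi$ is a bound. By Lemma \ref{scheme}(2) and maximality,
\[
b\models\Phi|N\quad\Longrightarrow\quad\Phi=\Phi_A(b/N)\tag{$*$}
\]
for every $A$-model $N$. In particular $\Phi$ contains the orbit of some tuple in the variables $x$, and we call $\Phi$ a \emph{bound for} any $b$ in this orbit. For each such $b$ there is an $A$-model $N$ with $b\models\Phi|N$. Every tuple has a bound, again by Lemma \ref{scheme}(2).

\begin{lem}\label{bound}
\leavevmode
\begin{enumerate}
\item \emph{(Extension)} If $\Phi$ is a bound and $b\models\Phi|C$, then for any $D$ there is $D'\equiv_{AC}D$ with $b\models\Phi|CD'$.
\item \emph{(Shrinking)} For any $A$-model $N$ and any $b$ and $D$, there is an $A$-model $N'$ with $N'\indu_N bD$ and $b\indh_A N'$.
\item \emph{(Restriction)} If $bc\indh_A C$, then $b\indh_A C$.
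\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose an $A$-model $N$ with $b\models\Phi|N$. By $(*)$ and Lemma \ref{scheme}(3), there is $C'\equiv_{Ab}C$ with $C'\indu_N b$. After moving $N$ over $Ab$, we may assume $C'=C$. By Lemma \ref{coheir}(1) there is $D'\equiv_{NC}D$ with $CD'\indu_N b$, and Lemma \ref{scheme}(1) applies.

(2) Let $\Psi\supseteq\Phi_A(b/N)$ be a bound and let $b'\models\Psi|N$. Lemma \ref{scheme}(3) gives $N'$ with $bN'\equiv_A b'N$ and $N'\indu_N bD$.

(3) By (1), we may assume that $C$ is an $A$-model $N$. By (2), there is an $A$-model $N'$ with $N'\indu_N bc$ and $b\indh_A N'$. By Lemma \ref{scheme}(1) and $(*)$, we have $\Phi_A(bc/N)=\Phi_A(bc/N')$. Hence $\Phi_A(b/N)=\Phi_A(b/N')$, which is a bound.
\end{proof}

\begin{rem}\label{overmodel}
If the base is a model $M$, then $b\indh_M M$ for every $b$, since any bound for $b$ is realized over $M$ by some $b'\equiv_M b$. By Lemma \ref{scheme}, $b\indh_M C$ then says exactly that $C\indu_M b$, that is, that $\tp(b/MC)$ is an heir over $M$. This explains the notation.
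\end{rem}

\subsection{Descent}

If $b\indh_A C$ and $N\subseteq C$ is an $A$-model, then $\tp(b/C)$ need not be an heir over $N$. The next lemma provides a replacement for $N$.

\begin{lem}[Descent]\label{descent}
Suppose $\Phi$ is a bound over $A$, $b\models\Phi|C$, and $N\subseteq C$ is an $A$-model. For any $D$ there is an $A$-model $M$ such that
\[
M\indu_N bCD\qquad\text{and}\qquad C\indu_M b.
\]
In particular $b\models\Phi|CM$.
\end{lem}

\begin{proof}
Let $\lambda=|T|+|b|+|C|$. We construct an increasing continuous chain $(M_i)_{i<\lambda^+}$ of $A$-models of size at most $\lambda$, and automorphisms $\sigma_i\in\Aut(\M/Ab)$, such that
\[
b\models\Phi|M_i,\qquad \sigma_i(M_i)\indu_N bCD,\qquad \sigma_i^{-1}(C)\subseteq M_{i+1}.
\]
Let $M_0=N$ and take unions at limits. Suppose $M_i$ is given. Since $\Phi=\Phi_A(b/N)$, Lemma \ref{scheme}(3) provides $\sigma_i$. By Lemma \ref{scheme}(1) we have $b\models\Phi|C\sigma_i(M_i)$, and therefore $b\models\Phi|\sigma_i^{-1}(C)M_i$. Lemma \ref{bound}(1) now provides $M_{i+1}$.

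By Lemma \ref{coheir}(4), there is $\delta$ with $\sigma_\delta^{-1}(C)\indu_{M_\delta}b$. Put $M=\sigma_\delta(M_\delta)$. The last assertion follows from Lemma \ref{scheme}(1).
\end{proof}

\subsection{Generic sequences}

\begin{defn}
Let $\Phi$ be a bound over $A$. A \emph{$\Phi$-sequence} is an $A$-indiscernible sequence $(b_i)_{i<\omega}$ with $b_i\models\Phi|b_{>i}$ for all $i$. A sequence is \emph{generic over $A$} if it is a $\Phi$-sequence for some bound $\Phi$ over $A$.
\end{defn}

If $N$ is an $A$-model and $b\models\Phi|N$, then every coheir sequence over $N$ starting with $b$ is a $\Phi$-sequence, by Lemma \ref{scheme}(1). So in any theory, over any base, every tuple starts a generic sequence. There is a partial converse.

\begin{lem}\label{generictest}
If $I=(b_i)_{i<\omega}$ is a $\Phi$-sequence, then there is an $A$-model $M$ such that $b_0\models\Phi|M$ and $I$ is a test sequence over $M$.
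\end{lem}

\begin{proof}
Fix an $A$-model $N_0$ and $n<\omega$. There is $N\equiv_A N_0$ with $b_i\models\Phi|Nb_{i+1}\ldots b_n$ for all $i\leq n$. To see this, treat $i=n,n-1,\ldots,0$ in turn. At stage $i$, use Lemma \ref{bound}(1) to move the model over $Ab_{i+1}\ldots b_n$; this preserves the conditions already arranged.

By compactness there is $N\equiv_A N_0$ with $b_i\models\Phi|Nb_{>i}$ for all $i<\omega$. By extraction and an automorphism over $A$, we may assume that $I$ is also $N$-indiscernible. Lemma \ref{descent}, applied with $C=NI^-$, gives an $A$-model $M$ with $M\indu_N I$, $I^-\indu_M b_0$ and $b_0\models\Phi|M$. Finally, $I$ is $M$-indiscernible by Lemma \ref{coheir}(2).
\end{proof}

\section{Kim-dividing}\label{kimdiv}

\emph{From here to the end of Section \ref{witn}, $T$ is NSOP$_1$ and $A$ is an arbitrary base.}

\subsection{Kim's lemma}

We first compare two models that give the same bound, and then compare two bounds.

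\begin{prop}\label{samebound}
Suppose $\Phi$ is a bound over $A$, and $N_0,N_1$ are $A$-models with $b\models\Phi|N_0$ and $b\models\Phi|N_1$. Let $R(x;y)$ be an $A$-relation. Then $R(x;b)$ Kim-divides over $N_0$ if and only if it Kim-divides over $N_1$.
\end{prop}

\begin{proof}
Moving $N_1$ over $Ab$ changes nothing. So, by $(*)$ and Lemma \ref{scheme}, we may assume $b\models\Phi|N_0N_1$. By Lemma \ref{bound}(1), $b$ then realizes $\Phi$ over a model containing both. It therefore suffices to treat the case $N_0\subseteq N_1$.

Choose a coheir sequence $I_1$ over $N_1$ starting with $b$. Then choose a coheir sequence $I_0$ over $N_0$ starting with $b$ such that $I_0^-\indu_{N_0}N_1I_1$. Put $C=N_1I_1^-I_0^-$. Two applications of Lemma \ref{scheme}(1) give $b\models\Phi|C$. By Lemma \ref{descent}, there is an $A$-model $M$ with $M\indu_{N_0}bC$ and $C\indu_M b$.

Both sequences are $N_0$-indiscernible, hence $M$-indiscernible, so both are test sequences over $M$. Thus, for $t=0,1$, the type $R(x;b)$ Kim-divides over $N_t$ if and only if $R$ is inconsistent along $I_t$, if and only if $R(x;b)$ Kim-divides over $M$.
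\end{proof}

\begin{prop}\label{twobounds}
Let $\Phi_0,\Phi_1$ be bounds for $b$ over $A$. There are a $\Phi_0$-sequence and a $\Phi_1$-sequence along which the same $A$-relations are consistent.
\end{prop}

\begin{proof}
Fix an enumerated $A$-model $P_0$.

\textbf{Claim}: For each $n<\omega$ there are $P\equiv_A P_0$, an $A$-model $N$, and pairs $(\overline c_i)_{i<n}$ such that, for all $i<n$ and $t<2$,
\[
c_{i,t}\models\Phi_t|N\overline c_{>i}\qquad\text{and}\qquad c_{i,0}\equiv_{P\overline c_{<i}}c_{i,1}.
\]

\emph{Proof of claim}: The case $n=0$ is trivial. Suppose we have these objects for $n$, and put $e=P\overline c_{<n}$ and $\mu=(2^{|T|+|e|+|b|})^+$. Choose tuples $d_j$ and $A$-models $N_j$ by recursion on $j<\mu$. First take $d_j\models\Phi_1|\bigcup_{k<j}N_k$. Then, as $d_j\equiv_A b$, take $N_j$ with $d_j\models\Phi_0|N_j$.

Let $D$ consist of all the $d_j$ and $N_j$, and let $e'=P'\overline c'_{<n}$ realize $\Phi_A(e/N)|D$. Then $e'\equiv_A e$. Moreover $c'_{i,t}\models\Phi_t|D\overline c'_{>i}$, since the conditions $c_{i,t}\models\Phi_t|N\overline c_{>i}$ say that certain $A$-relations belong to $\Phi_A(e/N)$. By the choice of $\mu$, there are $j<k<\mu$ with $d_j\equiv_{e'}d_k$. We have $d_j\models\Phi_0|N_j$ and $d_k\models\Phi_1|N_j$. So $P'$, $N_j$ and $(\overline c'_i)_{i\leq n}$, where $\overline c'_n=(d_j,d_k)$, satisfy the claim for $n+1$. \qed

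By compactness and extraction, we obtain an $A$-model $P$ and a $P$-indiscernible sequence $(\overline c_i)_{i<\omega}$ such that $c_{i,0}\equiv_{P\overline c_{<i}}c_{i,1}$ for all $i$, and $I_t=(c_{i,t})_{i<\omega}$ is a $\Phi_t$-sequence for $t=0,1$. Suppose an $A$-relation is consistent along exactly one of $I_0,I_1$. Then some formula over $P$ is consistent along one and $k$-inconsistent along the other, for some $k$. After absorbing its parameters into the $c_{i,t}$, Fact \ref{array} gives SOP$_1$, a contradiction.
\end{proof}

\begin{thm}[Kim's lemma]\label{kimslemma}
For an $A$-relation $R(x;y)$ and a tuple $b$, the following are equivalent:
\begin{enumerate}
\item $R$ is inconsistent along some generic sequence over $A$ starting with $b$.
\item $R$ is inconsistent along every generic sequence over $A$ starting with $b$.
\item $R(x;b)$ Kim-divides over some $A$-model $M$ with $b\indh_A M$.
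\item $R(x;b)$ Kim-divides over every $A$-model $M$ with $b\indh_A M$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\Phi$ be a bound for $b$. By Proposition \ref{samebound}, the statement ``$R(x;b)$ Kim-divides over $M$'' has the same truth value $\varepsilon(\Phi)$ for all $A$-models $M$ with $b\models\Phi|M$. By Lemma \ref{generictest} and invariance, $\varepsilon(\Phi)$ is also the truth value of ``$R$ is inconsistent along $I$'' for every $\Phi$-sequence $I$. By Proposition \ref{twobounds}, $\varepsilon(\Phi)$ does not depend on $\Phi$.
\end{proof}

\subsection{Kim-independence over a base}

The following definition makes sense in any theory.

\begin{defn}\label{def}
Let $R(x;y)$ be an $A$-relation, for example an $L(A)$-formula when $A$ is real. We say that $R(x;b)$ \emph{Kim-divides over $A$} if $R$ is inconsistent along some generic sequence over $A$ starting with $b$. We write $a\indK_A b$ if $R(x;b)$ does not Kim-divide over $A$, where $R$ is the orbit of $(a,b)$.
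\end{defn}

By Remark \ref{overmodel} and Theorem \ref{kimslemma}, this agrees with the definition of \cite{KR20} when $T$ is NSOP$_1$ and $A$ is a model.

\begin{prop}\label{basic}
Let $R(x;y)$ be an $A$-relation.
\begin{enumerate}
\item Let $M$ be an $A$-model with $b\indh_A M$. If $a\indK_M b$, then $a\indK_A b$. Conversely, if $R(x;b)$ does not Kim-divide over $A$, then it has a realization $a$ with $a\indK_M b$.
\item \emph{(Extension)} If $R(x;b)$ does not Kim-divide over $A$, then for any $c$ it has a realization $a$ with $a\indK_A bc$.
\item \emph{(Existence)} For all $a$ and $c$, there is $a'\equiv_A a$ with $a'\indK_A c$.
\item \emph{(Monotonicity and finite character)} $a\indK_A b$ if and only if $a'\indK_A b'$ for all finite subtuples $a'$ of $a$ and $b'$ of $b$.
\item \emph{(Type-definability)} For each $b$, the condition ``$y\equiv_A b$ and $x\indK_A y$'' is an $A$-relation.
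\end{enumerate}
\end{prop}

\begin{proof}
(1) follows from Theorem \ref{kimslemma} and Fact \ref{models}(1).

(2) Choose an $A$-model $M$ with $bc\indh_A M$. Then $b\indh_A M$ by restriction, so $R(x;b)$ does not Kim-divide over $M$. It therefore has a realization $a\indK_M bc$, and (1) gives $a\indK_A bc$.

(3) is the case of (2) in which $b$ is empty.

(4) Choose an $A$-model $M$ with $b\indh_A M$ and a coheir sequence $I$ over $M$ starting with $b$. By restriction, $I$ and all its projections to subtuples are generic over $A$. The orbit of $(a,b)$ is the conjunction of the orbits of the pairs $(a',b')$. Now apply Kim's lemma and compactness.

(5) Fix a generic sequence $I$ starting with $b$. The condition says that there is $(y_i)_{i<\omega}\equiv_A I$ with $y_0=y$ and $xy_i\equiv_A xy$ for all $i$.
\end{proof}

By (2) and (4), if $R(x;b)$ implies a finite disjunction of Kim-dividing relations, then $R(x;b)$ Kim-divides. In other words, Kim-forking and Kim-dividing coincide over $A$.

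\section{Symmetry}\label{symm}

Proposition \ref{basic}(1) turns $a\indK_A b$ into independence over a model chosen to suit $b$. We now replace that model by one which suits $a$ as well. We carry along a second tuple $a'$ for use in the next section.

\begin{lem}\label{transfer}
Suppose $N$ is an $A$-model, $b\indh_A N$, $a\indK_N b$ and $a'\indK_N b$. Then there is an $A$-model $M$ such that
\[
M\indu_N aa'b,\qquad aa'b\indh_A M,\qquad a\indK_M b,\qquad a'\indK_M b.
\]
\end{lem}

\begin{proof}
Let $\Phi=\Phi_A(b/N)$, which is a bound. Choose coheir sequences $I\equiv_N I'$ over $N$, both starting with $b$, such that $I$ is $Na$-indiscernible and $I'$ is $Na'$-indiscernible. Put $d=aa'II'$. By shrinking, there is an $A$-model $N'$ with $N'\indu_N d$ and $d\indh_A N'$. By Lemma \ref{scheme}(1) we have $b\models\Phi|NI^-$, and then $b\models\Phi|N'I^-$. Lemma \ref{descent} gives an $A$-model $M$ with $M\indu_{N'}Nd$ and $I^-\indu_M b$.

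By Lemma \ref{scheme}(1), $d\indh_A M$, so $aa'b\indh_A M$ by restriction. By Lemma \ref{coheir}(3), $M\indu_N d$. Hence $I\equiv_M I'$, the sequence $I$ is $Ma$-indiscernible, and $I'$ is $Ma'$-indiscernible. Now $I$ is a test sequence over $M$, and so is its conjugate $I'$. Therefore $a\indK_M b$ and $a'\indK_M b$.
\end{proof}

\begin{thm}[Symmetry]\label{symmetry}
We have $a\indK_A b$ if and only if there is an $A$-model $M$ with $ab\indh_A M$ and $a\indK_M b$. Consequently, $a\indK_A b$ if and only if $b\indK_A a$.
\end{thm}

\begin{proof}
Suppose $a\indK_A b$. By Proposition \ref{basic}(1) and an automorphism over $Ab$, there is an $A$-model $N$ with $b\indh_A N$ and $a\indK_N b$. Lemma \ref{transfer} gives $M$. The converse follows from restriction and Proposition \ref{basic}(1). The condition on $M$ is symmetric in $a$ and $b$ by Fact \ref{models}(2).
\end{proof}

\begin{cor}\label{himpliesK}
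If $a\indh_A b$, then $a\indK_A b$.
\end{cor}

\begin{proof}
By Lemma \ref{bound}(1), there is an $A$-model $N$ containing $b$ with $a\indh_A N$. Trivially $b\indK_N a$, so $b\indK_A a$. Apply symmetry.
\end{proof}

From now on we use symmetry without comment.

\section{The Independence Theorem}\label{it}

\subsection{Amalgamation of Lascar strong types}

\begin{lem}\label{lascarext}
If $a\indK_A b$, then for any $c$ there is $a'\equiv^L_{Ab}a$ with $a'\indK_A bc$.
\end{lem}

\begin{proof}
Let $D$ contain a realization of each Lascar strong type over $Ab$ in the variables of $c$. Every conjugate of $D$ over $Ab$ has the same property, so by extension we may assume $a\indK_A bD$. Choose $\sigma\in\Autf(\M/Ab)$ sending some tuple from $D$ to $c$, and put $a'=\sigma(a)$.
\end{proof}

\begin{thm}[Independence theorem]\label{IT}
Suppose $a_0\equiv^L_A a_1$, $a_0\indK_A b$, $a_1\indK_A c$ and $b\indK_A c$. Then there is $a$ such that $a\equiv^L_{Ab}a_0$, $a\equiv^L_{Ac}a_1$ and $a\indK_A bc$. Moreover, we may require $b\indK_A ac$ and $c\indK_A ab$.
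\end{thm}

\begin{proof}
We first reduce to the case where all four tuples enumerate $A$-models. By extension on each side, there are $A$-models $b^*\supseteq b$ and $c^*\supseteq c$ with $b^*\indK_A c^*$. By Lemma \ref{lascarext}, we may assume $a_0\indK_A b^*$ and $a_1\indK_A c^*$. By extension, there is an $A$-model $a_0^*\supseteq a_0$ with $a_0^*\indK_A b^*$. Take $\sigma\in\Autf(\M/A)$ with $\sigma(a_0)=a_1$. By Lemma \ref{lascarext}, there is $\tau\in\Autf(\M/Aa_1)$ such that $a_1^*=\tau\sigma(a_0^*)$ satisfies $a_1^*\indK_A c^*$. The theorem for the starred tuples implies it for the original ones, so we drop the stars. An automorphism fixing any one of $a_0$, $b$, $c$ now lies in $\Autf(\M/A)$, and Lascar strong types over $Ab$ or $Ac$ are just types.

Let $P(x;y)$ and $Q(x;z)$ be the orbits of $(a_0,b)$ and $(a_1,c)$. Call a tuple $e$ \emph{good} if $P(x;b)\wedge Q(x;e)$ does not Kim-divide over $A$. Goodness is preserved by automorphisms fixing $b$. We will show that, among tuples independent from $b$, it depends only on the Lascar strong type, and then exhibit one good tuple in the Lascar strong type of $c$. Fix a bound $\Phi$ for $b$.

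\medskip
\textbf{Claim 1}: Suppose $M$ is an $A$-model, $bee'\indh_A M$, $e\equiv_M e'$, $e\indK_M b$ and $e'\indK_M b$. Then $e$ is good if and only if $e'$ is good.

\emph{Proof of claim}: Suppose $e$ is good. As $be\indh_A M$, there is $f$ realizing $P(x;b)\wedge Q(x;e)$ with $f\indK_M be$. Choose $f'$ with $f'e'\equiv_M fe$. Fact \ref{models}(3) gives $f''$ with $f''\equiv_{Mb}f$, $f''\equiv_{Me'}f'$ and $f''\indK_M be'$. This tuple realizes $P(x;b)\wedge Q(x;e')$, and $f''\indK_A be'$ because $be'\indh_A M$. So $e'$ is good. The converse is symmetric. \qed

\medskip
\textbf{Claim 2}: If $e\indK_A b$, there is $e'\equiv^L_A e$ such that $b\models\Phi|e'$, and $e$ is good if and only if $e'$ is good.

\emph{Proof of claim}: By Proposition \ref{basic}(1) and an automorphism fixing $b$, there is an $A$-model $N$ with $b\models\Phi|N$ and $e\indK_N b$. Take $e'\equiv_N e$ with $e'\indu_N b$. Then $b\models\Phi|e'$ and $e'\indK_N b$. Let $M$ be given by Lemma \ref{transfer} for $e$, $e'$ and $b$. Since $M\indu_N ee'$, we have $e\equiv_M e'$, so Claim 1 applies. \qed

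\medskip
\textbf{Claim 3}: If $e\equiv^L_A e'$, $b\models\Phi|e$ and $b\models\Phi|e'$, then $e$ is good if and only if $e'$ is good.

\emph{Proof of claim}: Take an $A$-model $N$ containing $e$ with $b\models\Phi|N$. By Lemma \ref{scheme}(3), after moving $e'$ over $b$ we may assume $e'\indu_N b$, and so $b\models\Phi|ee'$. Choose tuples $e=e_0,\ldots,e_n=e'$ and $A$-models $N_k$ with $e_k\equiv_{N_k}e_{k+1}$ for $k<n$. By Lemma \ref{bound}(1), after moving these over $Aee'$, we may assume $b\models\Phi|N_ke_ke_{k+1}$ for all $k<n$.

Fix $k<n$ and put $d=be_ke_{k+1}$. By shrinking, there is an $A$-model $N'$ with $N'\indu_{N_k}d$ and $d\indh_A N'$. Then $e_k\equiv_{N'}e_{k+1}$ and $b\models\Phi|N'e_ke_{k+1}$. Lemma \ref{descent} gives an $A$-model $M$ with $M\indu_{N'}d$ and $e_ke_{k+1}\indu_M b$. The first of these conditions yields $e_k\equiv_M e_{k+1}$ and $d\indh_A M$. By Claim 1, $e_k$ is good if and only if $e_{k+1}$ is good. \qed

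\medskip
\textbf{Claim 4}: There is a good $e\equiv^L_A c$ with $e\indK_A b$.

\emph{Proof of claim}: Since $a_0\equiv^L_A a_1$, there is $c'$ with $a_0c'\equiv^L_A a_1c$. By Theorem \ref{symmetry}, there is an $A$-model $N$ with $a_0b\indh_A N$ and $a_0\indK_N b$. We have $c'\indK_A a_0$ and $a_0\indh_A N$. So, after moving $c'$ over $a_0$, we may assume $c'\indK_N a_0$. Choose $e\equiv_N c'$ with $e\indK_N b$, and then $f$ with $fe\equiv_N a_0c'$. Note that $e\equiv^L_A c$, and that $e\indK_A b$ because $b\indh_A N$.

Fact \ref{models}(3) gives $f'$ with $f'\equiv_{Nb}a_0$, $f'\equiv_{Ne}f$ and $be\indK_N f'$. As $f'\equiv_N a_0$, we have $f'\indh_A N$, and hence $be\indK_A f'$. Since $f'$ realizes $P(x;b)\wedge Q(x;e)$, the tuple $e$ is good. \qed

\medskip
Apply Claim 2 both to $c$ and to the tuple given by Claim 4, and compare the results using Claim 3. This shows that $c$ is good.

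Finally, take an $A$-model $M$ with $bc\indh_A M$ and $b\indK_M c$. There is a realization $f$ of $P(x;b)\wedge Q(x;c)$ with $f\indK_M bc$. By Fact \ref{models}(3), there is $a$ with $a\equiv_{Mb}f$, $a\equiv_{Mc}f$, $a\indK_M bc$, $ac\indK_M b$ and $ab\indK_M c$. Each of $bc$, $b$ and $c$ is $\indh$-independent from $M$ over $A$, so the three independences hold over $A$ by Proposition \ref{basic}(1).
\end{proof}

\subsection{$G$-compactness}

Recall that $T$ is \emph{$G$-compact over $A$} if $\equiv^L_A$ is type-definable on tuples of every length.

\begin{cor}\label{Gcompact}
Let $M_0$ be an $A$-model. Then $a\equiv^L_A b$ if and only if there are a tuple $c$ and $A$-conjugates $M_1,M_2$ of $M_0$ with $a\equiv_{M_1}c\equiv_{M_2}b$. In particular, every NSOP$_1$ theory is $G$-compact over every base.
\end{cor}

\begin{proof}
Suppose $a\equiv^L_A b$. By Lemma \ref{lascarext} there is $\sigma\in\Autf(\M/A)$ such that $c=\sigma(a)$ satisfies $c\indK_A ab$. Choose $m$ enumerating an $A$-conjugate of $M_0$ with $m\indK_A a$. Then $\sigma(m)\equiv^L_A m$ and $\sigma(m)\indK_A c$. Theorem \ref{IT} gives $m_1$ with
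\[
m_1a\equiv_A ma\equiv_A\sigma(m)c\equiv_A m_1c.
\]
So $a\equiv_{M_1}c$, where $M_1$ is enumerated by $m_1$. We find $M_2$ in the same way. The converse is clear, and the stated condition on $(a,b)$ is type-definable.
\end{proof}

For a group $G$ definable over a real set $A$, let $G^{00}_A$ and $G^{000}_A$ be the smallest subgroups of bounded index which are, respectively, type-definable over $A$ and invariant over $A$.

\begin{cor}
If $G$ is definable over a real set $A$ in an NSOP$_1$ theory, then $G^{00}_A=G^{000}_A$.
\end{cor}

\begin{proof}
We use the reduction of Gismatullin and Newelski \cite{GN08}. Name $A$, and add a new sort $X$ with a regular action of $G$ and no other structure. Fix $p\in X$. By \cite{GN08}, $g\cdot p$ and $p$ have the same Lascar strong type if and only if $g\in G^{000}_A$. Once $p$ is named, $X$ is just a copy of $G$. So the new theory is NSOP$_1$ and defines no new subsets of $G$. By Corollary \ref{Gcompact}, $G^{000}_A$ is type-definable in $T$. Being $A$-invariant, it is type-definable over $A$.
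\end{proof}

\section{Witnesses, transitivity and local character}\label{witn}

\subsection{Witnesses}

An $A$-indiscernible sequence $(b_i)_{i<\omega}$ is \emph{$\indK$-Morley over $A$} if $b_i\indK_A b_{<i}$ for all $i$. We call it \emph{reverse $\indK$-Morley} if $b_i\indK_A b_{>i}$ for all $i$. By compactness, reversing the order turns either kind of sequence into the other, without changing which $A$-relations are consistent along it. Generic sequences are reverse $\indK$-Morley by Corollary \ref{himpliesK}.

\begin{lem}\label{chain}
Suppose $I=(b_i)_{i<\omega}$ is reverse $\indK$-Morley over $A$, $b=b_0$, and $b\indK_A c$. Then there is an $Ac$-indiscernible $J\equiv_{Ab}I$ with $b\indK_A cJ^-$.
\end{lem}

\begin{proof}
Fix $n<\omega$. By downward induction on $k\leq n$, we find $c_k$ such that $c_k\indK_A b_k\ldots b_n$ and, for $k\leq i\leq n$,
\[
c_kb_i\equiv_A cb\qquad\text{and}\qquad b_i\indK_A c_kb_{i+1}\ldots b_n.
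\]
Take any $c_n$ with $c_nb_n\equiv_A cb$. Given $c_{k+1}$, choose $c'$ with $c'b_k\equiv^L_A c_{k+1}b_n$. Theorem \ref{IT}, including its last clause, amalgamates the type of $c_{k+1}$ over $Ab_{k+1}\ldots b_n$ with that of $c'$ over $Ab_k$, and gives $c_k$.

By Proposition \ref{basic}(5) and compactness, there is $c^*$ with $c^*b_i\equiv_A cb$ and $b_i\indK_A c^*b_{>i}$ for all $i<\omega$. These conditions, and the type of $I$ over $A$, are preserved when we extract an $Ac^*$-indiscernible sequence $(b'_i)_{i<\omega}$. Let $J$ be its image under an automorphism over $A$ taking $c^*b'_0$ to $cb$.
\end{proof}

\begin{thm}[Witnessing]\label{witnessing}
Let $I$ be a $\indK$-Morley or reverse $\indK$-Morley sequence over $A$ starting with $b$, and let $R(x;y)$ be an $A$-relation. Then $R(x;b)$ Kim-divides over $A$ if and only if $R$ is inconsistent along $I$.
\end{thm}

\begin{proof}
We may assume that $I$ is reverse $\indK$-Morley. Let $J$ be a generic sequence over $A$ starting with $b$. Choose an $A$-model $M_0$ with $b\indK_A M_0$, and put $\lambda=|T|+|b|+|M_0|$. We build an increasing continuous chain $(M_\alpha)_{\alpha<\lambda^+}$ of models of size at most $\lambda$ with $b\indK_A M_\alpha$.

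Given $M_\alpha$, two applications of Lemma \ref{chain} yield $M_\alpha$-indiscernible sequences $I_\alpha\equiv_{Ab}I$ and $J_\alpha\equiv_{Ab}J$ with $b\indK_A M_\alpha I_\alpha^-J_\alpha^-$. By extension, we can choose $M_{\alpha+1}\supseteq M_\alpha I_\alpha^-J_\alpha^-$. At limits we use finite character.

By Lemma \ref{coheir}(4), there is $\delta$ such that both $I_\delta$ and $J_\delta$ are test sequences over $M_\delta$. So $R$ is consistent along $I$ if and only if it is consistent along $J$, and Theorem \ref{kimslemma} finishes the proof.
\end{proof}

\begin{cor}
Suppose $A$ is real, $\varphi(x;y)\in L(A)$, and $I$ is a non-forking Morley sequence over $A$ starting with $b$. Then $\varphi(x;b)$ Kim-divides over $A$ if and only if $\varphi$ is inconsistent along $I$.
\end{cor}

\begin{proof}
Kim-dividing implies dividing, so $I$ is $\indK$-Morley over $A$.
\end{proof}

Thus Kim's lemma for non-forking Morley sequences holds in any type that has one. If $T$ satisfies the existence axiom, then our relation $\indK$ is that of \cite{DKR22}.

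\subsection{Transitivity}

As in \cite{KR21}, we look for a sequence which is a witness over two bases at once. Here it is enough to choose a suitable bound.

\begin{thm}[Transitivity]\label{transitivity}
Suppose $b\indK_A c$.
\begin{enumerate}
\item For every $A$-relation $R$, the type $R(x;b)$ Kim-divides over $A$ if and only if it Kim-divides over $Ac$.
\item If $b\indK_{Ac}d$, then $b\indK_A cd$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\Theta$ consist of the relation $x\equiv_{Ac}b$ and, for each finite $y$, the relation ``$x\equiv_A b$ and $y\indK_A x$''. These are $Ac$-relations by Proposition \ref{basic}(5), and they form a scheme by extension. Let $\Psi\supseteq\Theta$ be a bound over $Ac$, and let $I$ be a $\Psi$-sequence starting with $b$. Then $I$ is generic over $Ac$ and, by finite character, reverse $\indK$-Morley over $A$. So (1) follows from Theorems \ref{kimslemma} and \ref{witnessing}.

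For (2), we have $d\indK_{Ac}b$, so after moving $I$ over $Acb$ we may assume that it is $Acd$-indiscernible. Then $cd\indK_A b$ by Theorem \ref{witnessing}.
\end{proof}

\subsection{Local character}

Write $[B]^{\leq\lambda}$ for the set of subsets of $B$ of size at most $\lambda$. A subset of $[B]^{\leq\lambda}$ is a \emph{club} if it is cofinal under inclusion and closed under unions of nonempty increasing chains of length at most $\lambda$.

\begin{thm}[Local character]\label{local}
Let $B$ be a real set, let $a$ be a tuple, and let $\lambda\geq|T|+|a|$. Then $\{A\in[B]^{\leq\lambda}:a\indK_A B\}$ is a club.
\end{thm}

\begin{proof}
Let $\Phi$ be a bound for $a$ over $B$, say $\Phi=\Phi_B(a/N)$. Then $a\models\Phi|B$, and a partial type over $B$ lies in $\Phi$ if and only if each of its formulas does. By maximality and compactness, for each $L(B)$-formula $\psi(x;y)\notin\Phi$ there is a finite set $F_\psi$ of $L(B)$-formulas in $\Phi$ such that $F_\psi\cup\{\psi\}$ is not a scheme.

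Every member of $[B]^{\leq\lambda}$ is contained in some $A\in[B]^{\leq\lambda}$ such that $F_\psi\subseteq L(A)$ whenever $\psi\in L(A)\setminus\Phi$. For such $A$, the $A$-relations in $\Phi$ form a bound over $A$. So $a\indh_A B$, and $a\indK_A B$ by Corollary \ref{himpliesK}. This proves cofinality.

Now let $A\subseteq B$ be the union of a chain of sets $A_i$ with $a\indK_{A_i}B$. If $B\indK_A a$ fails, then some formula $\varphi(y;a)\in\tp(B/Aa)$ Kim-divides over $A$. Choose $i$ with $\varphi\in L(A_i)$. Since $a\indK_{A_i}A$, Theorem \ref{transitivity}(1) shows that $\varphi(y;a)$ Kim-divides over $A_i$. This contradicts $B\indK_{A_i}a$.
\end{proof}

\section{Characterizing NSOP$_1$ theories}\label{char}

\subsection{The Main Theorem}

We now drop the assumption that $T$ is NSOP$_1$. Kim-dividing and $\indK$ are as in Definition \ref{def}.

\begin{thm}\label{main}
For a complete theory $T$, the following are equivalent. In (2) and (4)--(7), $A$ may range either over all real sets or over all sets of hyperimaginaries.
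\begin{enumerate}
\item $T$ is NSOP$_1$.
\item Kim's lemma: if $R(x;b)$ Kim-divides over $A$, then $R$ is inconsistent along every generic sequence over $A$ starting with $b$.
\item Local character: for every finite tuple $a$ and real set $B$, the set of $A\in[B]^{\leq|T|}$ with $a\indK_A B$ is a club.
\item Symmetry: $a\indK_A b$ if and only if $b\indK_A a$.
\item The independence theorem: if $a_0\equiv^L_A a_1$, $a_0\indK_A b$, $a_1\indK_A c$ and $b\indK_A c$, then there is $a$ with $a\equiv^L_{Ab}a_0$, $a\equiv^L_{Ac}a_1$ and $a\indK_A bc$.
\item Transitivity: if $a\indK_A c$ and $a\indK_{Ac}b$, then $a\indK_A cb$.
\item Witnessing: if $R(x;b)$ Kim-divides over $A$, then $R$ is inconsistent along every $\indK$-Morley sequence over $A$ starting with $b$.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorems \ref{kimslemma}, \ref{local}, \ref{symmetry}, \ref{IT}, \ref{transitivity} and \ref{witnessing}, (1) implies all the other conditions.

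Now suppose $T$ has SOP$_1$. We show that (2)--(7) fail over real sets. The arguments are of the kind used in \cite{CR16,KR20,KRS19,KR21}; we give them because outside NSOP$_1$ our definition need not agree with the one used there. In any theory, coheir sequences over a model are generic over it. Also, if $\tp(a/Ab)$ is finitely satisfiable in $A$, then it does not divide over $A$, so $a\indK_A b$.

Fix a Skolemization. By Fact \ref{array}, extraction and compactness, there are $\varphi(x;y)\in L$, a finite tuple $a$ and a sequence $(\overline c_i)_{i<|T|^+}$ with the following properties. In the Skolemized language, the sequence is $a$-indiscernible and $c_{i,0}\equiv_{\overline c_{<i}}c_{i,1}$. Moreover, $\varphi(a;c_{i,0})$ holds for all $i$, and the formulas $\varphi(x;c_{i,1})$ are pairwise inconsistent.

For a limit ordinal $\delta<|T|^+$, let $M_\delta$ be the Skolem hull of $\overline c_{<\delta}$. For $t=0,1$, let $q_t$ be the limit of the $L$-types $\tp(c_{i,t}/\M)$ along an ultrafilter on $\delta$ containing all final segments. Both are global coheirs of $\tp(c_{\delta,0}/M_\delta)$, and $(c_{\delta+n,t},\ldots,c_{\delta,t})$ begins a Morley sequence in $q_t$ over $M_\delta$ for every $n$. So $\varphi$ is consistent along Morley sequences in $q_0$ and inconsistent along those in $q_1$. Thus (2) and (7) fail.

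If $d$ is any tuple containing $c_{\delta,0}$, then $q_1$ extends to a global coheir of $\tp(d/M_\delta)$, so
\[
a\indK_{M_\delta}d\quad\text{fails.}\tag{$\dagger$}
\]
The $M_\delta$ form a club of subsets of their union $B$. Since any two clubs meet, $(\dagger)$ shows that (3) fails.

Put $M=M_\omega$ and $b=c_{\omega,0}$. By indiscernibility $b\indu_M a$, so (4) fails by $(\dagger)$.

For (5), choose $e$ with $eb\equiv_M c_{\omega,1}c_{\omega+1,1}$. Then $e\equiv_M b$, $e\indu_M b$ and $b\indu_M a$. So (5) would give $f$ with $f\equiv_{Mb}e$ and $f\equiv_{Ma}b$. Then $a$ would realize the inconsistent formula $\varphi(x;f)\wedge\varphi(x;b)$.

For (6), let $(a_i)_{i\leq\omega}$ be a Morley sequence over $M$ in a global coheir, with $a_\omega=a$. Since $b\indu_M a$, we may assume by Lemma \ref{coheir} that it is $Mb$-indiscernible. Put $c=a_{<\omega}$. Then $a\indu_M c$, and $\tp(a/Mcb)$ is finitely satisfiable in $c$. So $a\indK_M c$ and $a\indK_{Mc}b$, while $a\indK_M cb$ fails by $(\dagger)$.
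\end{proof}

\subsection{Uniqueness}

Finally, we check that nothing depends on our choice of generic sequences. The following is a Kim--Pillay theorem in the style of \cite{KR21,CKR23}, with no assumption on forking.

\begin{thm}
$T$ is NSOP$_1$ if and only if there is an $\Aut(\M)$-invariant ternary relation $\ind$ on small real sets with the following properties over every real set $A$:
\begin{enumerate}
\item Strong finite character: if $a\ind_A b$ fails, then there is a formula in $\tp(a/Ab)$ such that $a'\ind_A b$ fails for each of its realizations $a'$.
\item Existence and extension: $a\ind_A A$; and if $a\ind_A b$, then for any $c$ there is $a'\equiv_{Ab}a$ with $a'\ind_A bc$.
\item Monotonicity and symmetry.
\item The independence theorem, as in Theorem \ref{main}(5).
\item Witnessing: if $(b_i)_{i<\omega}$ is $Aa$-indiscernible and $b_i\ind_A b_{<i}$ for all $i$, then $a\ind_A b_0$.
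\end{enumerate}
In this case $\ind=\indK$ over every real set.
\end{thm}

\begin{proof}
If $T$ is NSOP$_1$, we have shown that $\indK$ has these properties; (1) follows from Proposition \ref{basic}(5). Conversely, suppose $\ind$ has them. By \cite[Proposition 5.8]{CR16}, properties (1)--(4) over models imply that $T$ is NSOP$_1$.

Fix $A$ and $b$. Let $\Theta$ be the set of $L(A)$-formulas $\psi(x;y)$ such that $\psi(b;c)$ holds whenever $c\ind_A b$. It contains $\tp(b/A)$, and it is a scheme by (2) and (3). We claim that $b\models\Theta|d$ implies $d\ind_A b$. If not, (1) gives a formula $\psi(b;y)$, true of $d$, which holds of no tuple $d'\ind_A b$ in the variables of $d$. By (2) and (3), any finite $c\ind_A b$ in the variables $y$ extends to such a tuple $d'$. So $\neg\psi\in\Theta$, a contradiction.

Let $\Phi\supseteq\Theta$ be a bound over $A$, and let $I=(b_i)_{i<\omega}$ be the reversal of a $\Phi$-sequence, with $b_0=b$. By the claim, $b_i\ind_A b_{<i}$ for all $i$. By Theorem \ref{kimslemma}, $a\indK_A b$ holds if and only if the orbit of $(a,b)$ is consistent along $I$. If it is consistent, then some $Ab$-conjugate of $I$ is $Aa$-indiscernible, so $a\ind_A b$ by (5). Conversely, suppose $a\ind_A b$. Since the $b_i$ have the same Lascar strong type, induction on $n$ using (4) gives $a_n\ind_A b_{\leq n}$ with $a_nb_i\equiv_A ab$ for all $i\leq n$. So the orbit of $(a,b)$ is consistent along $I$.
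\end{proof}

\end{document}
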